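\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=3cm,right=3cm,top=4cm,bottom=4cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[citecolor=blue,colorlinks=true]{hyperref}
\setenumerate{label={\rm (\alph*)}}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{Theorem*}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\bR}{\mathbf{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\clF}{\mathcal{F}}
\newcommand{\clG}{\mathcal{G}}
\newcommand{\clM}{\mathcal{M}}
\newcommand{\clN}{\mathcal{N}}
\newcommand{\clT}{\mathcal{T}}
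\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}


\begin{document}

\title[A mixing flow for the Euler equations]{A mixing flow for the 3D Euler equations in absolute equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the incompressible Euler equations on the torus of dimension three, or of any dimension $d\ge2$, with the velocity distributed as a divergence-free white noise. This is the Gibbs measure of the kinetic energy, which Hopf and Lee identified as a formal equilibrium in 1952. Under this measure the nonlinear term has infinite variance, so that the existence of a dynamics, let alone its ergodicity, is unclear once the Galerkin cutoff is removed. We construct a one-parameter group of homeomorphisms of a negative Sobolev space which preserves white noise, is mixing, and conserves the renormalized energy. Almost every orbit solves the Euler equations in the sense of distributions, with a nonlinear term that is independent of the regularization. We also construct flows with almost periodic orbits, so the equations alone do not decide whether equipartition takes place. We know of no earlier construction of an ergodic deterministic flow for the untruncated Euler equations at a Gibbs equilibrium.
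\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For many Hamiltonian partial differential equations it is now understood how to turn the formal Gibbs measure into an invariant measure of a global flow. The program goes back to Lebowitz, Rose and Speer \cite{LRS} and to Bourgain \cite{Bourgain}; see \cite{BDNY} for a recent result and further references. One proves local well-posedness on the support of the measure, and then uses the invariance of the truncated measures to extend the solutions to all times. The method gives no information on ergodicity.

For ideal fluids already the first step breaks down. Lee \cite{Lee} observed that the Galerkin truncations of the Euler equations preserve phase volume as well as energy. They therefore preserve the Gaussian measure which gives the same mean energy to every Fourier mode. Hopf \cite{Hopf} found the same measure as a formal stationary solution of his functional equation. This \emph{absolute equilibrium}, together with the hypothesis that the dynamics is ergodic and relaxes to it, became a reference point of the statistical theory of turbulence, see \cite{Orszag,Kraichnan}. Relaxation is observed in simulations of the truncated system \cite{CBDB}. Without the truncation the measure is a white noise, and every Fourier coefficient of the nonlinear term has infinite variance. There is then no local theory, and not even a vector field.

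The rigorous results on Gaussian equilibria of the Euler equations concern a smoother measure, which is available only in two dimensions. Albeverio and Cruzeiro \cite{AC} constructed stationary solutions whose \emph{vorticity} is a white noise. Flandoli \cite{Flandoli} obtained such solutions from point vortices, and the modified surface quasi-geostrophic equations were treated in \cite{NPST}. In these works the nonlinear term is square integrable. The solutions come from a compactness argument and are not known to be functions of their initial values. For the obstructions to the invariance of more regular Gaussian measures we refer to \cite{BL,Liu}.

Two general methods are available in the absence of uniqueness. Selection theorems \cite{CK,BFH} extract a measurable semiflow from compact sets of solutions, but it need not be continuous or invertible, nor preserve a given measure. Convex integration \cite{DS} yields ergodic stationary solutions of the 3D Euler equations \cite{HZZ}. These are measures on the space of trajectories, and their law at a fixed time is not prescribed. As far as we know, it has remained open whether the untruncated equations have any flow which preserves the absolute equilibrium, and whether such a flow can be ergodic.

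In this paper we answer both questions affirmatively. We consider, on the torus $\bT^d$ with $d\ge2$, the system
\begin{equation}\label{eq:euler}
\begin{aligned}
\partial_t u+\Div(u\otimes u)+\nabla p&=0,\\
\Div u&=0,
\end{aligned}
\end{equation}
and we denote by $\mu$ the law of the divergence-free white noise. It is carried by the Sobolev space $\bH^{-s}$ for $s>d/2$. Since $\Div(u\otimes u)$ has no meaning at a fixed time, it has to be defined after integration in time, as for the energy solutions of \cite{GJ}. We require the time-integrated Fourier series of this term to converge \emph{absolutely}, see Definition~\ref{def:weak}. Then all mollifiers and all Fourier cutoffs give the same space-time distribution, and no counterterm is needed. In particular, our solutions are weak solutions in the extended sense of Christ \cite{Christ}. Products defined by absolutely convergent Fourier series are also used in \cite{GMPR}.

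Our first result is the following, see Theorem~\ref{thm:mixing} for the complete statement. We write $u^\eps$ for a mollification of $u$.

\begin{Theorem*}
There is a continuous one-parameter group $(\Phi_t)_{t\in\bR}$ of homeomorphisms of $\bH^{-s}$ which preserves $\mu$, and such that $t\mapsto\Phi_t(u)$ is a weak solution of \eqref{eq:euler} for $\mu$-almost every $u$. It conserves energy, in the sense that
\[
\|(\Phi_t u)^\eps\|_{L^2}^2-\|u^\eps\|_{L^2}^2\to0\quad\text{in }L^2(\mu)\text{ as }\eps\to0,
\]
and it is \textbf{mixing}: for all Borel sets $A_1,A_2$,
\[
\lim_{t\to\infty}\mu\big(A_1\cap\Phi_t^{-1}A_2\big)=\mu(A_1)\mu(A_2).
\]
\end{Theorem*}

Hence, along almost every solution, all Fourier modes carry the same energy on time average. The solutions also obey the classical chain rule, so the evolution of nonlinear observables contains no It\^o-type correction. Our second result shows that the opposite behavior is compatible with the equations as well, see Theorem~\ref{thm:integrable}.

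\begin{Theorem*}
There is a group with all the above properties except mixing, which commutes with the translations of $\bT^d$ and has only almost periodic orbits. It is not ergodic. Moreover, $\mu$-almost every initial condition gives rise to infinitely many weak solutions.
\end{Theorem*}

Both flows have the form $\Gamma\circ R_t\circ\Gamma^{-1}$, where $R_t$ is linear and $\Gamma$ is an infinite composition of measure preserving diffeomorphisms. Successive conjugations of this kind go back to Anosov and Katok \cite{AK}. At each step we cancel the error in the equation for the low modes by the interaction of pairs of high modes. This idea is due to Shnirelman \cite{Shnirelman}, and we use it in a form close to that of \cite{Christ}. The new difficulty is that no waves may be added, because at each time the high modes must be exactly Gaussian and independent of the low ones. We distribute the correction over $J$ pairs and correlate each of them by an amount of order $1/J$. Independence is restored by moving the low modes by an amount of order $J^{-1/2}$. The two effects together form a divergence-free vector field on the phase space. The fluctuations of the nonlinear term, of order $J^{1/2}$, are then removed by a fast rotation of the high modes.

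The theorems assert the existence of flows in a class where uniqueness fails. We do not show that these flows are limits of the Galerkin dynamics or of smooth solutions, and we say nothing about the ergodicity of the truncated equations. The equations are verified on a set of full measure, and we make no claim about data of finite energy. Finally, the proof uses the infinite variance of the nonlinear term, so it does not apply to the solutions of \cite{AC}.

Section~\ref{sec:notation} fixes the notation, introduces the linear flows $R_t$ and defines weak solutions. Section~\ref{sec:step} contains one step of the iteration, which is summarized in Proposition~\ref{prop:step}. In Section~\ref{sec:flow} we pass to the limit and prove the main results. Two auxiliary lemmas are proved in Appendix~\ref{app}.

\section{Notation}\label{sec:notation}

Throughout, $d\ge2$ and $s>d/2$ are fixed. The symbol $\les$ denotes an inequality up to a constant, and subscripts indicate parameters on which the constant depends. The torus $\bT^d=\bR^d/(2\pi\bZ)^d$ carries the normalized Lebesgue measure. Let $\bZ^d_0=\bZ^d\setminus\{0\}$, and let $\bZ^d_+$ consist of the vectors whose first nonzero coordinate is positive. For $\xi\in\bR^d\setminus\{0\}$ we denote by $\Pi_\xi$ the orthogonal projection of $\bC^d$ onto $\xi^\perp$.

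For $\beta\in\bR$, let $\bH^\beta$ be the space of real, divergence-free distributions with zero mean such that
\[
|u|_\beta^2:=\sum_{k\in\bZ^d_0}|k|^{2\beta}|\hat u_k|^2<\infty .
\]
We write $(\cdot,\cdot)$ for the inner product of $\bH^0$ and for the induced duality. The fields with wave vectors $\pm k$ form a subspace $E_k=E_{-k}$ of dimension $2(d-1)$, and $\pi_k$ is the orthogonal projection onto it. For a finite set $K$ of wave vectors we define $E_K$ and $\pi_K$ accordingly. We fix an orthonormal basis $(e_l)$ of $\bH^0$ made up of bases of the spaces $E_k$, and put $x_l(u)=(u,e_l)$. A \emph{polynomial} is a polynomial $F$ in finitely many $x_l$, and $\nabla F=\sum_l\partial_lF\,e_l$.

The \emph{white noise} $\mu$ is the probability measure on $\bH^{-s}$ under which the $x_l$ are independent standard Gaussian variables. We denote the integral against $\mu$ by $\E$. A \emph{measure preserving flow} is a jointly continuous group $\Psi=(\Psi_t)_{t\in\bR}$ of maps of $\bH^{-s}$ which preserve $\mu$. For such a flow and a continuous $g\in L^1(\mu)$ we set
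\begin{equation}\label{eq:seminorm}
[g]_{\Psi,T}:=\E\sup_{|t|\le T}\Big|\int_0^tg\circ\Psi_\tau\,d\tau\Big|\le2T\,\E|g| .
\end{equation}

A \emph{mollifier} is an even real Schwartz function $\chi$ on $\bR^d$ with $\chi(0)=1$, and $u^\eps$ is the field with Fourier coefficients $\chi(\eps k)\hat u_k$. Let $\clM$ be the set of even functions $m:\bZ^d_0\to[-1,1]$ such that
\begin{equation}\label{eq:M}
|m(j)-m(j')|\le\frac{|j-j'|}{|j|}\qquad\text{whenever }|j-j'|\le|j|/2 .
\end{equation}
Since $|\xi||\nabla\chi(\xi)|$ is bounded, there is $c_\chi>0$ such that $c_\chi\chi(\eps\,\cdot)\in\clM$ for all $\eps>0$.

\subsection{The nonlinear term}\label{sec:nonlinear}

A \emph{pair} is a set $P=\{j,j'\}$ of two linearly independent vectors of $\bZ^d$ such that $k(P):=j+j'\in\bZ^d_+$. With $k=k(P)$ we put
\[
I_P(u):=-\ii\big[(k\cdot\hat u_j)\hat u_{j'}+(k\cdot\hat u_{j'})\hat u_j\big]\in\bC^d .
\]
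Parallel wave vectors do not interact, because $j\cdot\hat u_j=0$. Hence, for smooth $u$, the $k$-th Fourier coefficient of $-\Div(u\otimes u)$ is $\sum_{k(P)=k}I_P(u)$. Let $B_P(u)$ be the element of $E_k$ whose $k$-th coefficient is $\Pi_kI_P(u)$. Then $B:=\sum_PB_P$ is the Leray projection of $-\Div(u\otimes u)$, and \eqref{eq:euler} reads $\partial_tu=B(u)$. For a polynomial $F$ and a multiplier $m$ we write
\[
G^F_P:=(B_P,\nabla F),\qquad m_P:=m(j)m(j') .
\]

A vector of $\bZ^d$ is \emph{primitive} if its coordinates have greatest common divisor one. A \emph{line} is a set $\{ij:i\in\bZ\setminus\{0\}\}$ with $j$ primitive. The lines form a partition of $\bZ^d_0$. We identify a finite set $\Lambda$ of lines with its union, and $\#\Lambda$ is the number of lines in it. Two lines carry at most one pair with a given sum $k$, and $\E|I_P|\les_d|k(P)|$. Therefore every measure preserving flow satisfies
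\begin{equation}\label{eq:count}
\sum_{P\subset\Lambda,\ k(P)=k}[I_P]_{\Psi,T}\les_dT(\#\Lambda)^2|k| .
\end{equation}
The error in the equation is measured by the \emph{defect}
\begin{equation}\label{eq:defect}
D_T(F;\Lambda,\Psi):=\E\sup_{|t|\le T}\Big|F\circ\Psi_t-F-\sum_{P\subset\Lambda}\int_0^tG_P^F\circ\Psi_\tau\,d\tau\Big| .
\end{equation}
Only finitely many terms of this sum are nonzero.

\subsection{Linear flows}\label{sec:linear}

Let $\theta=(\theta_\ell)$ be a family of real numbers indexed by the lines. We denote by $\Theta_\theta$ the operator which multiplies $\hat u_k$ by $e^{\ii\theta_\ell}$ and $\hat u_{-k}$ by $e^{-\ii\theta_\ell}$ for $k\in\ell\cap\bZ^d_+$. It is an isometry of each $\bH^\beta$.

Let $S$ be the outward shift along the lines. For primitive $j$ and $i\ge1$, it moves the Fourier coefficient at $ij$ to $(i+1)j$. It is an isometry of $\bH^0$, and both $S$ and its adjoint $S^*$ are bounded on each $\bH^\beta$. We fix $\kappa\in\{0,1\}$ and define
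\[
A:=\kappa|j|^{-d}(S-S^*)\quad\text{on the line through the primitive vector }j .
\]
The operator $A$ is skew-adjoint on $\bH^0$ with norm at most $2$. It is bounded on each $\bH^\beta$ and commutes with every $\Theta_\theta$. For a family of frequencies $\Omega=(\Omega_\ell)$ we set
\[
R^\Omega_t:=\Theta_{t\Omega}\,e^{tA}.
\]

\begin{Lemma}\label{lem:linear}
For every $\Omega$, the group $R^\Omega$ is a measure preserving flow, and it is mixing if $\kappa=1$. For every mollifier and every $t\in\bR$,
\begin{equation}\label{eq:linenergy}
|(R^\Omega_tu)^\eps|_0^2-|u^\eps|_0^2\to0\quad\text{in }L^2(\mu)\text{ as }\eps\to0 .
\end{equation}
\end{Lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{lem:linear}}]
The group is strongly continuous on each $\bH^\beta$ and isometric on $\bH^0$. For divergence-free trigonometric polynomials $\varphi,\psi$ with zero mean we have
\[
\E\,e^{\ii(R^\Omega_tu,\varphi)+\ii(u,\psi)}=\exp\Big(-\tfrac12|\varphi|_0^2-\tfrac12|\psi|_0^2-(\varphi,R^\Omega_t\psi)\Big).
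\]
Taking $\psi=0$ shows that $\mu$ is invariant. The exponentials are total in $L^2(\mu)$ and $\Theta_\theta$ preserves each $E_k$. So mixing follows if $e^{tA}\to0$ weakly on $\bH^0$. On each line, $S$ is a finite sum of copies of the unilateral shift of $\ell^2(\bN)$. Conjugation by the diagonal matrix $(\ii^n)_{n\ge1}$ and the sine transform turn $S-S^*$ into multiplication by $\pm2\ii\cos\vartheta$ on $L^2(0,\pi)$. For $\kappa=1$ the weak convergence is thus the Riemann--Lebesgue lemma.

To prove \eqref{eq:linenergy}, let $m=\chi(\eps\,\cdot)$. The rotation $\Theta_\theta$ does not change $|u^\eps|_0$. Hence the expression in \eqref{eq:linenergy} equals $\int_0^tg_\eps(e^{\tau A}u)\,d\tau$, where
\[
g_\eps(u)=2\kappa\sum_{j\in\bZ^d_+\text{ primitive}}|j|^{-d}\sum_{i\ge1}\big(m((i+1)j)^2-m(ij)^2\big)\,(\pi_{(i+1)j}u,S\pi_{ij}u).
\]
The inner products are orthogonal in $L^2(\mu)$ and have variance $2(d-1)$. The differences of $m^2$ are $\les_\chi\eps|j|$, and the sum over $i$ of their absolute values is $\les_\chi1$. Therefore $\E g_\eps^2\les_{d,\chi}\sum_j|j|^{-2d}\min(1,\eps|j|)\to0$. We conclude by the invariance of $\mu$.
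\end{proof}

\subsection{Definition of weak solution}\label{sec:weak}

\begin{Definition}[Weak solution]\label{def:weak}
A function $u\in C(\bR;\bH^{-s})$ is a \emph{weak solution} of \eqref{eq:euler} if
\begin{enumerate}
\item there is $\beta>0$ such that, for every $T>0$,
\begin{equation}\label{eq:abs}
\sum_P|k(P)|^{-\beta}\sup_{|t|\le T}\Big|\int_0^tI_P(u(\tau))\,d\tau\Big|<\infty;
\end{equation}
\item for all $k\in\bZ^d_+$ and $t\in\bR$,
\begin{equation}\label{eq:weak}
\pi_ku(t)-\pi_ku(0)=\sum_{k(P)=k}\int_0^tB_P(u(\tau))\,d\tau .
\end{equation}
\end{enumerate}
We say that $u$ \emph{satisfies the chain rule} if, for every polynomial $F$ and every mollifier,
\begin{equation}\label{eq:chain}
F(u(t))-F(u(0))=\lim_{\eps\to0}\int_0^t\big(B(u^\eps(\tau)),\nabla F(u(\tau))\big)\,d\tau
\end{equation}
locally uniformly in $t$.
\end{Definition}

Both notions are invariant under translations in time.

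\begin{Remark}
Let $u$ be a weak solution. Let $m_N$ be any uniformly bounded sequence of rapidly decreasing multipliers which tends to $1$ pointwise, and let $u_N$ have the Fourier coefficients $m_N(k)\hat u_k$. By \eqref{eq:abs} and dominated convergence, $\int_0^t\Div(u_N\otimes u_N)\,d\tau$ converges in the Sobolev norm of order $-\beta$, locally uniformly in $t$. The limit does not depend on the sequence. This defines $\Div(u\otimes u)$ as a distribution on $\bR\times\bT^d$. By \eqref{eq:weak}, the Leray projection of $\partial_tu+\Div(u\otimes u)$ vanishes. Thus \eqref{eq:euler} holds in the sense of distributions for some pressure $p$.
\end{Remark}

\section{Iteration step}\label{sec:step}

Let $\Lambda$ be a finite set of lines. We denote by $\clG(\Lambda)$ the group of maps
\[
u\mapsto\gamma(\pi_Ku)+u-\pi_Ku ,
\]
where $K\subset\Lambda$ is finite and $\gamma$ is a diffeomorphism of $E_K$ which preserves volume and norm, and for which $\gamma-\id$ and $\gamma^{-1}-\id$ are bounded together with all their derivatives. These maps are bi-Lipschitz homeomorphisms of $\bH^{-s}$ and preserve $\mu$.

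\begin{Definition}[Approximate flow]
An \emph{approximate flow} is a triple $(\Lambda,\Omega,\Gamma)$, where $\Lambda$ is a finite set of lines, $\Omega$ vanishes outside $\Lambda$, and $\Gamma\in\clG(\Lambda)$. The associated measure preserving flow is $\Psi_t=\Gamma\circ R^\Omega_t\circ\Gamma^{-1}$.
\end{Definition}

For $n\in\bN$ let $K_n=\{k\in\bZ^d_+:|k|\le n\}$. Let $\clF_n$ be the finite set of monomials of degree at most $n$ in the coordinates of $E_{K_n}$. In this section we fix $n$ and an approximate flow $(\Lambda,\Omega,\Gamma)$ with $K_n\subset\Lambda$. Our aim is to modify it so that the defects of all $F\in\clF_n$ become small.

\subsection{The residual}\label{sec:residual}

Let $\clT$ be a smooth, totally antisymmetric $3$-tensor field on a Euclidean space, which has polynomial growth together with all its derivatives. We define the vector field
\begin{equation}\label{eq:nambu}
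(\clN\clT)^a:=-x_c\,\partial_b\clT^{abc},
\end{equation}
where repeated indices $a,b,c$ are summed. We call such fields \emph{Nambu fields}, after \cite{Nambu}. They are divergence-free and tangent to the spheres centered at the origin. The next lemma is where the Liouville theorem and the conservation of energy enter the proof.

\begin{Lemma}\label{lem:residual}
There are a finite set $K$ with $K_n\subset K\subset\Lambda$ and a Nambu field $r=\clN\clT_0$ on $X:=E_K$ such that, for all $F\in\clF_n$, the functions $G_P^F$ with $P\subset\Lambda$ depend only on $\pi_Ku$, and
\begin{equation}\label{eq:residual}
F\circ\Psi_t-F-\sum_{P\subset\Lambda}\int_0^tG_P^F\circ\Psi_\tau\,d\tau=\int_0^t(r\cdot\nabla F)\circ\Psi_\tau\,d\tau .
\end{equation}
If $\kappa=0$ and $\Gamma$ commutes with the translations of $\bT^d$, then $\clT_0$ can be chosen invariant under them.
\end{Lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{lem:residual}}]
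Let $K'\subset\Lambda$ be a finite set which contains $K_n$ and the modes on which $\Gamma$ acts. Let $K$ consist of $K'$, the neighbors of the elements of $K'$ on their lines, and the members of all pairs $P\subset\Lambda$ with $k(P)\in K_n$. Then $\dim X\ge4$.

Let $L$ be the compression to $X$ of the generator of $R^\Omega$. It is a skew-symmetric linear vector field. Let $V$ be its push-forward under $\Gamma|_X$. The generator couples only neighboring modes, so
\[
\frac{d}{dt}\pi_{K'}\Psi_tu=\pi_{K'}V(\pi_K\Psi_tu).
\]
The Galerkin field $B_K:=\pi_KB|_X$ satisfies $x\cdot B_K(x)=0$. It is harmonic, since each $B_P$ is bilinear in two different modes. Moreover, $B_K\cdot\nabla F=\sum_{P\subset\Lambda}G_P^F$ for $F\in\clF_n$. Thus \eqref{eq:residual} holds with $r=V-B_K$, which is a Nambu field by Lemma~\ref{lem:nambu}.

Under the last assumption, $r$ is invariant under the translations, which act orthogonally on $X$. It then suffices to average $\clT_0$ over $\bT^d$.
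\end{proof}

Fix a smooth function $\zeta_0:[0,\infty)\to[0,1]$ which equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. For $\varrho\ge1$ let
\[
\clT(x):=\zeta_0(|x|^2/\varrho^2)\clT_0(x),\qquad w:=\clN\clT=\zeta_0(|x|^2/\varrho^2)\,r .
\]
The last equality holds because $x_bx_c\clT_0^{abc}=0$. By \eqref{eq:residual} and \eqref{eq:seminorm},
\begin{equation}\label{eq:wdefect}
[w\cdot\nabla F]_{\Psi,T}\le D_T(F;\Lambda,\Psi)+2T\epsilon_\varrho,\qquad\epsilon_\varrho:=\max_{F\in\clF_n}\E|(r-w)\cdot\nabla F|,
\end{equation}
and $\epsilon_\varrho\to0$ as $\varrho\to\infty$. For each basis vector $e_l\in E_{K_n}$ we define compactly supported vector fields $W_l$ and $V_l$ on $X$ by
\[
W_l^c:=\partial_b\clT^{lbc},\qquad V_l^b:=x_c\clT^{lbc}.
\]
The antisymmetry of $\clT$ gives
\begin{equation}\label{eq:W}
W_l^c=-W_c^l,\qquad\Div W_l=0,\qquad x\cdot V_l=0,\qquad x\cdot W_l=\Div V_l=-w^l .
\end{equation}
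Unless stated otherwise, sums over $l$ below run over $e_l\in E_{K_n}$.

\subsection{Choice of the high modes}\label{sec:modes}

\begin{Lemma}\label{lem:modes}
Let $J\in\bN$, $\eta\in(0,1/2]$ and $M\ge n+1$. There are $j_*\in\bZ^d_0$ and pairs $P_{k,\alpha}=\{j_{k,\alpha},j'_{k,\alpha}\}$ with $k(P_{k,\alpha})=k$, for $k\in K_n$ and $\alpha\in\{1,\dots,J\}$, such that
\begin{enumerate}
\item the vectors $j_{k,\alpha}$, $j'_{k,\alpha}$ are primitive and lie on distinct lines, none of which is in $\Lambda$;
\item $|j_{k,\alpha}-j_*|\le\eta|j_*|$ and $|j'_{k,\alpha}+j_*|\le\eta|j_*|$;
\item $\dist(j_{k,\alpha},\bR k)>M$;
\item the covariance operator $C_{k,\alpha}$ of the $E_k$-valued random variable $B_{P_{k,\alpha}}$ is invertible, and $\|C_{k,\alpha}^{-1}\|\les_d|k|^{4d+2}$.
\end{enumerate}
\end{Lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{lem:modes}}]
The unit vectors $\xi$ with $\min(|k\cdot\xi|,|\Pi_\xi k|)<|k|^{-d}$ form a set of measure $\les_d|k|^{-d-1}$. By the Borel--Cantelli lemma we can fix a unit vector $\xi$ and $c>0$, depending only on $d$, such that
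\[
\min(|k\cdot\xi|,|\Pi_\xi k|)\ge c|k|^{-d}\qquad\text{for all }k\in\bZ^d_0 .
\]
We may decrease $\eta$. We will choose all $j_{k,\alpha}$ in the ball of radius $\eta L/4$ around $L\xi$, with $L$ large, and take one of them as $j_*$. Then (b) holds. So does (c), if $\eta$ is small and $L$ is large, because no $k\in K_n$ is parallel to $\xi$.

Given $k\in K_n$, take a basis of $\bZ^d$ in which $k=(g,0,\dots,0)$. Let $j=(j^1,\dots,j^d)$ in this basis. If $|j^2|$ is a prime which divides neither $j^1$ nor $j^1-g$, then $j$ and $k-j$ are both primitive. The second coordinate of $\xi$ in this basis is the scalar product of $\xi$ with an element of $\bZ^d_0$, so it is not zero. The ratio of consecutive primes tends to $1$. Hence the number of such vectors $j$ in our ball tends to infinity with $L$. We can therefore choose the $j_{k,\alpha}$ one after another so that all the vectors $j_{k,\alpha}$ and $-j'_{k,\alpha}=j_{k,\alpha}-k$ are distinct. No two of them are opposite, and $\Lambda$ contains only finitely many primitive vectors. This gives (a) for large $L$.

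To prove (d), let $P=\{j,j'\}$ with $k(P)=k$, let $\varphi\in E_k$, and put $v=\overline{\hat\varphi_k}$. The vectors $\hat u_j$ and $\hat u_{j'}$ are independent circular complex Gaussians with covariances $\Pi_j$ and $\Pi_{j'}$. Thus
\[
\E(B_P,\varphi)^2=2\,\E|I_P\cdot v|^2=2\big|\Pi_jk\otimes\Pi_{j'}v+\Pi_jv\otimes\Pi_{j'}k\big|^2 .
\]
If $\Pi_j$ and $\Pi_{j'}$ are replaced by $\Pi_\xi$, the right-hand side is at least $4|\Pi_\xi k|^2|\Pi_\xi v|^2$. Since $k\cdot v=0$, we have $|\Pi_\xi v|\ge|v||k\cdot\xi|/|k|$. This gives the lower bound $2c^4|k|^{-4d-2}|\varphi|_0^2$. As $K_n$ is finite, half of this bound persists when $\eta$ is small and $L$ is large.
\end{proof}

The lines through $j_{k,\alpha}$ and $j'_{k,\alpha}$ are called \emph{active}, and each is the \emph{partner} of the other. The active lines with a given index $\alpha$ form the \emph{group} $\alpha$. Let $\Lambda'$ consist of $\Lambda$, the active lines, and the lines through $K_{n+1}$. A line is \emph{new} if it lies in $\Lambda'$ but not in $\Lambda$. A pair is \emph{new} if it is contained in $\Lambda'$ but not in $\Lambda$.

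In the rest of this section, constants denoted by $C$ or implied by $\les$ without subscript may depend on $d$, $n$, $(\Lambda,\Omega,\Gamma)$ and $\varrho$. They do not depend on $J$, $\eta$, $M$ or on the chosen pairs.

\subsection{The conjugation}\label{sec:conj}

Let
\[
Y_\alpha:=\bigoplus_{k\in K_n}\big(E_{j_{k,\alpha}}\oplus E_{j'_{k,\alpha}}\big),\qquad Y:=\bigoplus_{\alpha=1}^JY_\alpha .
\]
We denote by $x$, $y_\alpha$ and $y$ the components of $u$ in $X$, $Y_\alpha$ and $Y$. We define maps with values in $E_{K_n}$ by
\[
B_\alpha:=\sum_{k\in K_n}B_{P_{k,\alpha}},\qquad Q_\alpha:=\sum_{k\in K_n}C_{k,\alpha}^{-1}B_{P_{k,\alpha}},\qquad Q:=\frac1J\sum_{\alpha=1}^JQ_\alpha .
\]
The components of $B_\alpha$ and $Q_\alpha$ are harmonic quadratic forms on $Y_\alpha$ with coefficients $\les1$. The definition of $C_{k,\alpha}$ and Gaussian integration by parts give
\begin{equation}\label{eq:dual}
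\E[Q^l_\alpha B_\alpha^{l'}]=\mathbf 1_{l=l'},\qquad\E[\nabla Q^l_\alpha\cdot\nabla B_\alpha^{l'}]=2\cdot\mathbf 1_{l=l'} .
\end{equation}
On $X\oplus Y$ we consider the following vector fields, which we also regard as differential operators:
\[
Z_\alpha:=\sum_l\Big(Q^l_\alpha(y_\alpha)W_l(x)+\tfrac12w^l(x)\nabla Q_\alpha^l(y_\alpha)\Big),\qquad Z:=\frac1J\sum_{\alpha=1}^JZ_\alpha .
\]
The first term of $Z_\alpha$ moves the low modes, and the second one correlates the high modes. To obtain uniform bounds we localize $Z$ by setting
\begin{equation}\label{eq:Ztilde}
\zeta(y):=\zeta_0\big(J^{1/2}|Q(y)|^2\big)\,\zeta_0\Big(\frac{|y|^2}{2\dim Y}\Big),\qquad\tilde Z:=\zeta Z+\frac12\sum_l(\nabla\zeta\cdot\nabla Q^l)V_l .
\end{equation}
The field $\tilde Z$ is smooth and compactly supported. Let $h$ be its time-one map, extended by the identity on all other modes.

\begin{Lemma}\label{lem:h}
The map $h$ belongs to $\clG(\Lambda')$, and $h(u)=u$ unless $|x|\le2\varrho$ and $|y|^2\le4\dim Y$. For all $u\in\bH^{-s}$ and $m\in\clM$,
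\begin{equation}\label{eq:h}
|h(u)-u|_0\les J^{-1/4},\qquad\Big|\sum_{k\in\bZ^d_+}m(k)^2\big(|\pi_kh(u)|_0^2-|\pi_ku|_0^2\big)\Big|\les J^{-1/4}+\eta J .
\end{equation}
If $\clT_0$ is invariant under the translations of $\bT^d$, then $h$ commutes with them.
\end{Lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{lem:h}}]
We have $y\cdot\nabla Q^l=2Q^l$ and $\Delta Q^l=0$. By \eqref{eq:W}, the fields $Z$ and $V_l$ are therefore orthogonal to $(x,y)$, and $\Div Z=0$. Moreover,
\[
\Div\tilde Z=\frac12\sum_lw^l\,\nabla Q^l\cdot\nabla\zeta+\frac12\sum_l(\nabla\zeta\cdot\nabla Q^l)\Div V_l=0 .
\]
So the flow of $\tilde Z$ preserves volume and norm, and $h\in\clG(\Lambda')$.

The support of $\tilde Z$ is invariant under this flow. On it we have $|x|\le2\varrho$, $|y|^2\le4\dim Y\les J$ and $|Q|\les J^{-1/4}$. It follows that $|\nabla Q|\les|y|/J\les J^{-1/2}$ and $|\nabla\zeta|\les J^{-1/4}$ there. Hence $|\tilde Z|\les J^{-1/4}$, which is the first bound in \eqref{eq:h}.

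By this bound, the modes of $X$ contribute $\les J^{-1/4}$ to the sum in \eqref{eq:h}. On the modes of $Y$ we replace $m(k)^2$ by $m(j_*)^2$. By \eqref{eq:M} and Lemma~\ref{lem:modes}(b), the error is $\les\eta J$. What remains is bounded by the change of $|y|^2$. Up to its sign this equals the change of $|x|^2$, so it is $\les J^{-1/4}$.

Finally, each $B_P$ is equivariant under translations, and translations preserve $\mu$. Thus $C_{k,\alpha}$ commutes with them, $Q$ is equivariant, and $\zeta$ is invariant. If $\clT_0$ is invariant, then so is $\tilde Z$.
\end{proof}

\subsection{Averages over the phases}\label{sec:averages}

The operators $\Theta_\theta$, with $\theta$ supported on the new lines, form a compact torus $\mathbb T$. It preserves $\mu$, fixes $x$, and commutes with $\Psi_t$. For a function $g$ on $\bH^{-s}$ we write
\[
\overline g:=\int_{\mathbb T}g\circ\Theta_\theta\,d\theta
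\]
for the average with respect to the normalized Haar measure. Averaging is a contraction of $L^2(\mu)$. The change of sign on any set of new lines belongs to $\mathbb T$, and a function which is odd under such a change has average zero. We denote by $\sigma_\alpha$ the change of sign on the lines through the vectors $j_{k,\alpha}$, $k\in K_n$. Thus $\sigma_\alpha$ acts on one member of each pair of the group $\alpha$.

\begin{Lemma}\label{lem:expansion}
Let $f$ be a polynomial in $x$ and in the modes on the lines of the group $\alpha$. Assume that its degree, its number of variables and its coefficients are $\les1$, and that $f\circ\sigma_\alpha=-f$. Then
\[
\Big\|\overline{f\circ h}-\frac1J\,\overline{Z_\alpha f}\Big\|_{L^2(\mu)}\les J^{-3/2}.
\]
\end{Lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{lem:expansion}}]
Since the flow of $\tilde Z$ preserves $\mu$, Taylor's formula gives
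\[
\big\|f\circ h-f-\tilde Zf-\tfrac12\tilde Z^2f\big\|_{L^2(\mu)}\le\|\tilde Z^3f\|_{L^2(\mu)} .
\]
On the open set $\{J^{1/2}|Q|^2<1,\ |y|^2<2\dim Y\}$ we have $\tilde Z^if=Z^if$ for all $i$. Both $JQ$ and $|y|^2-\dim Y$ are sums of $J$ independent centered variables with uniformly bounded moments. Their norms in every $L^q(\mu)$, $q<\infty$, are therefore $O(J^{1/2})$. So the measure of the complement of this set decays faster than any power of $J$. For $i\le3$, the $L^4(\mu)$ norms of $\tilde Z^if$ and $Z^if$ are bounded by a fixed power of $J$. We may thus replace $\tilde Z$ by $Z$ in the last display, with an error $\les J^{-3/2}$.

The field $Z_\alpha$ changes sign under $\sigma_\alpha$ and is invariant under $\sigma_{\alpha'}$ for $\alpha'\ne\alpha$. Hence $Z_{\alpha_1}\cdots Z_{\alpha_i}f$ is even or odd under $\sigma_{\alpha'}$, according to whether $\alpha'$ occurs an even or an odd number of times in $(\alpha,\alpha_1,\dots,\alpha_i)$. Its average vanishes unless every index occurs an even number of times. Consequently,
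\[
\overline f=0,\qquad\overline{Zf}=\frac1J\,\overline{Z_\alpha f},\qquad\overline{Z^2f}=0 .
\]
For the same reason, $Z_{\alpha_1}Z_{\alpha_2}Z_{\alpha_3}f$ and $Z_{\alpha_4}Z_{\alpha_5}Z_{\alpha_6}f$ are orthogonal in $L^2(\mu)$ unless every index occurs an even number of times in $(\alpha_1,\dots,\alpha_6)$. There are at most $15J^3$ such sextuples, and each of these functions has norm $\les1$. Thus $\|Z^3f\|_{L^2(\mu)}^2\les J^{-3}$.
\end{proof}

For $i\ge1$ we write $iP=\{ij,ij'\}$ if $P=\{j,j'\}$. For $F\in\clF_n$ we put
\[
G^{F,i}:=\sum_{\alpha=1}^J\sum_{k\in K_n}G^F_{iP_{k,\alpha}} .
\]
All terms of this sum vanish if $i>n$.

\begin{Lemma}\label{lem:averages}
Let $F\in\clF_n$.
\begin{enumerate}
\item Let $P$ be a new pair with $|k(P)|\le M$. If $P$ is not of the form $iP_{k,\alpha}$ with $i\ge1$, then $\overline{G^F_P\circ h}=0$. If $P$ is not of the form $P_{k,\alpha}$, then $\overline{I_P\circ h}=0$.
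\item For $1\le i\le n$,
\[
\big\|\overline{G^{F,i}\circ h}-\mathbf 1_{i=1}\,w\cdot\nabla F\big\|_{L^2(\mu)}\les J^{-1/2}.
\]
\item For $k\in K_n$ and $1\le T\le n$,
\[
\sum_{\alpha=1}^J\big[\,\overline{I_{P_{k,\alpha}}\circ h}\,\big]_{\Psi,T}\le C_{d,T}|k|^{4d+4}\sum_{e_l\in E_k}[w^l]_{\Psi,T}+CJ^{-1/2},
\]
where $C_{d,T}$ depends only on $d$ and $T$.
\end{enumerate}
\end{Lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{lem:averages}}]
(a) Write $P=\{j,j'\}$ with $j$ on a new line. Let $\sigma$ change the sign on this line and, if the line is active, also on its partner. Then $\sigma$ preserves $x$, $Q$ and $|y|$, so it commutes with $h$. Unless $j'$ lies on the partner line, $I_P$ and $G_P^F$ are odd under $\sigma$, and both averages vanish.

In the remaining case $P=\{ij_{k,\alpha},i'j'_{k,\alpha}\}$ with nonzero integers $i,i'$, and
\[
k(P)=(i-i')j_{k,\alpha}+i'k .
\]
Lemma~\ref{lem:modes}(c) forces $i=i'$, and $k(P)\in\bZ^d_+$ forces $i\ge1$. If $i\ge2$, then $h$ does not act on the modes of $P$. In that case $I_P\circ h=I_P$, which is odd under $\sigma_\alpha$.

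(b) Let $f_\alpha=\sum_kG^F_{iP_{k,\alpha}}$. By Lemma~\ref{lem:expansion}, $\overline{G^{F,i}\circ h}$ equals $J^{-1}\sum_\alpha\overline{Z_\alpha f_\alpha}$ up to an error $\les J^{-1/2}$ in $L^2(\mu)$. The variables $\overline{Z_\alpha f_\alpha}$ are bounded in $L^2(\mu)$. Conditionally on $x$ they are independent, with means $\E[Z_\alpha f_\alpha\,|\,x]$. We can thus replace them by these means, with another error $\les J^{-1/2}$.

If $i\ge2$, each term of $Z_\alpha f_\alpha$ is a function of $(x,y)$ times a component of some $B_{iP_{k,\alpha}}$. The latter is centered and independent of $(x,y)$, so the conditional mean is zero. If $i=1$, then $f_\alpha=\sum_lB_\alpha^l\partial_lF$, and \eqref{eq:dual} gives
\[
\E[Z_\alpha f_\alpha\,|\,x]=\sum_lW_l\cdot\nabla\partial_lF+\sum_lw^l\partial_lF=w\cdot\nabla F .
\]
The first sum vanishes because $W_l^c$ is antisymmetric in $l$ and $c$.

(c) We apply Lemma~\ref{lem:expansion} to the real and imaginary parts of the components of $I_{P_{k,\alpha}}$. Up to an error $\les J^{-3/2}$ in $L^2(\mu)$, the function $\overline{I_{P_{k,\alpha}}\circ h}$ equals
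\[
\frac1J\sum_{e_l\in E_k}w^l\,c^l_\alpha,\qquad c^l_\alpha:=\frac12\,\overline{\nabla Q^l_\alpha\cdot\nabla I_{P_{k,\alpha}}} .
\]
The other indices $l$ do not contribute, since for them $Q^l_\alpha$ does not depend on the modes of $P_{k,\alpha}$. By Lemma~\ref{lem:modes}(d), $c_\alpha^l$ is a quadratic form in $4(d-1)$ variables with coefficients $\les_d|k|^{4d+4}$.

Under $\Psi$, the modes in $\Lambda$ and those outside $\Lambda$ evolve separately, the latter by $e^{tA}$. Hence $c(t):=c^l_\alpha\circ\Psi_t$ is a continuously differentiable process which is independent of the process $w^l\circ\Psi_t$. Moreover, $\E|c(t)|+\E|\dot c(t)|\les_d|k|^{4d+4}$. Integration by parts gives
\[
\sup_{|t|\le T}\Big|\int_0^t(w^l\circ\Psi_\tau)\,c(\tau)\,d\tau\Big|\le\sup_{|t|\le T}\Big|\int_0^tw^l\circ\Psi_\tau\,d\tau\Big|\,\Big(|c(0)|+2\int_{-T}^T|\dot c(\tau)|\,d\tau\Big).
\]
We take expectations, use the independence, and sum over $l$ and $\alpha$.
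\end{proof}

\subsection{The new approximate flow}\label{sec:new}

We can now state the outcome of the step. The constant $C_{d,T}$ is that of Lemma~\ref{lem:averages}(c).

\begin{Proposition}\label{prop:step}
For every $\delta>0$ there is an approximate flow $(\Lambda',\Omega',h\circ\Gamma)$ with $\Lambda'\supset\Lambda\cup K_{n+1}$, $\Omega'=\Omega$ on $\Lambda$ and $h\in\clG(\Lambda')$, whose flow $\Psi'$ has the following properties for all $F\in\clF_n$ and $T\in\{1,\dots,n\}$.
\begin{enumerate}[label={\bf (P\arabic*)}]
\item\label{P1} \textbf{Displacement:} For all $u\in\bH^{-s}$ and $m\in\clM$, both left-hand sides in \eqref{eq:h} are at most $\delta$.
\item\label{P2} \textbf{Defect:} $D_T(F;\Lambda',\Psi')\le\delta$.
\item\label{P3} \textbf{Mollified sums:}
\[
\E\sup_{m\in\clM}\sup_{|t|\le T}\Big|\sum_{P\text{ new}}m_P\int_0^tG_P^F\circ\Psi'_\tau\,d\tau\Big|\le D_T(F;\Lambda,\Psi)+\delta .
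\]
\item\label{P4} \textbf{Absolute sums:} For every $k\in\bZ^d_+$,
\[
\sum_{P\text{ new},\ k(P)=k}[I_P]_{\Psi',T}\le\delta|k|^2+\mathbf 1_{|k|\le n}\,C_{d,T}|k|^{4d+4}\sum_{e_l\in E_k}D_T(x_l;\Lambda,\Psi).
\]
\item\label{P5} \textbf{Symmetry:} If $\kappa=0$ and $\Gamma$ commutes with the translations of $\bT^d$, then so does $h$.
\end{enumerate}
\end{Proposition}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:step}}]
The number $\#\Lambda'$ is bounded in terms of $d$, $n$, $\#\Lambda$ and $J$. By \eqref{eq:count}, for each $J$ we can therefore fix $M\ge n+1$ so that \ref{P4} holds for all $|k|>M$ and every measure preserving flow. We use this $M$ in Lemma~\ref{lem:modes}.

Let $\omega$ be a family of frequencies which vanishes outside the new lines and is rationally independent on them. For $\lambda>0$ put $\Omega'=\Omega+\lambda\omega$. Then
\[
\Psi'_t=h\circ\Psi^\lambda_t\circ h^{-1},\qquad\Psi^\lambda_t:=\Theta_{\lambda t\omega}\circ\Psi_t .
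\]
Since $h$ preserves $\mu$, Lemma~\ref{lem:fast} shows that, for every polynomial $g$,
\begin{equation}\label{eq:limit}
[g]_{\Psi',T}=[g\circ h]_{\Psi^\lambda,T}\to\big[\,\overline{g\circ h}\,\big]_{\Psi,T}\qquad\text{as }\lambda\to\infty .
\end{equation}

We begin with \ref{P2}. In the expectation which defines $D_T(F;\Lambda',\Psi')$ we substitute $h(u)$ for $u$. The functions $F$ and $\sum_{P\subset\Lambda}G_P^F$ are polynomials in $x$. By Lemma~\ref{lem:h}, composition with $h$ changes them by $\les J^{-1/4}$, uniformly on $\bH^{-s}$. They are also invariant under $\mathbb T$. So \eqref{eq:residual} gives
\[
D_T(F;\Lambda',\Psi')\le CJ^{-1/4}+\Big[r\cdot\nabla F-\sum_{P\text{ new}}G_P^F\circ h\Big]_{\Psi^\lambda,T}.
\]
By Lemma~\ref{lem:fast} and Lemma~\ref{lem:averages}(a),(b), the upper limit of the right-hand side as $\lambda\to\infty$ is at most
\begin{equation}\label{eq:b2}
2T\epsilon_\varrho+CJ^{-1/4}.
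\end{equation}

Next we consider \ref{P3}. By \eqref{eq:limit} and Lemma~\ref{lem:averages}(a), the finitely many relevant pairs which are not of the form $iP_{k,\alpha}$ do not contribute in the limit. For $P=iP_{k,\alpha}$ and $m\in\clM$, condition \eqref{eq:M} and Lemma~\ref{lem:modes}(b) give $|m_P-m(ij_*)^2|\le2\eta$. These pairs thus contribute at most $\sum_{i=1}^n[G^{F,i}]_{\Psi',T}+C\eta J$. By \eqref{eq:limit}, Lemma~\ref{lem:averages}(b) and \eqref{eq:wdefect}, the upper limit of the left-hand side of \ref{P3} is at most
\begin{equation}\label{eq:b3}
D_T(F;\Lambda,\Psi)+2T\epsilon_\varrho+CJ^{-1/2}+C\eta J .
\end{equation}

Finally, let $|k|\le M$. By \eqref{eq:limit} and Lemma~\ref{lem:averages}(a), the left-hand side of \ref{P4} tends to zero if $|k|>n$. If $|k|\le n$, then by Lemma~\ref{lem:averages}(c) and \eqref{eq:wdefect} its limit is at most
\begin{equation}\label{eq:b4}
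C_{d,T}|k|^{4d+4}\sum_{e_l\in E_k}\big(D_T(x_l;\Lambda,\Psi)+2T\epsilon_\varrho\big)+CJ^{-1/2}.
\end{equation}

The factors of $\epsilon_\varrho$ in \eqref{eq:b2}--\eqref{eq:b4} do not depend on $\varrho$, and only finitely many $F$, $T$ and $k$ are involved. We choose first $\varrho$ large, then $J$ large, then $\eta$ small, and last $\lambda$ large. Together with Lemma~\ref{lem:h}, this yields \ref{P1}--\ref{P4}. Property \ref{P5} follows from Lemmas~\ref{lem:residual} and~\ref{lem:h}.
\end{proof}

\section{Measure preserving flows}\label{sec:flow}

We now iterate Proposition~\ref{prop:step}. The following theorem covers both values of $\kappa$.

\begin{Theorem}\label{thm:conj}
Let $\kappa\in\{0,1\}$, $\delta\in(0,1]$ and $\lambda_0\in\bR$. There are frequencies $\Omega$, equal to $\lambda_0$ on the coordinate axes, and a $\mu$-preserving homeomorphism $\Gamma$ of $\bH^{-s}$ with $\sup_u|\Gamma(u)-u|_0\le\delta$, such that the flow $\Phi_t:=\Gamma\circ R_t^\Omega\circ\Gamma^{-1}$ has the following properties.
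\begin{enumerate}
\item For $\mu$-almost every $u$, the orbit $t\mapsto\Phi_tu$ is a weak solution of \eqref{eq:euler} and satisfies the chain rule.
\item For every $t$ and every mollifier, $|(\Phi_tu)^\eps|_0^2-|u^\eps|_0^2\to0$ in $L^2(\mu)$ as $\eps\to0$.
\item If $\kappa=0$, then $\Gamma$ commutes with the translations of $\bT^d$.
\end{enumerate}
\end{Theorem}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:conj}}]
\emph{Step 1. The iteration.} Let $\Lambda_1$ consist of the coordinate axes, let $\Omega_1=\lambda_0$ on them, and let $\Gamma_1=\id$. In step $n\ge1$ we apply Proposition~\ref{prop:step} to $(\Lambda_n,\Omega_n,\Gamma_n)$ with a number $\delta_n$ in place of $\delta$. This gives $(\Lambda_{n+1},\Omega_{n+1},\Gamma_{n+1})$ with $\Gamma_{n+1}=h_n\circ\Gamma_n$. We denote the flow of the $n$-th triple by $\Psi^{(n)}$.

The number $\delta_n$ is chosen when the $n$-th triple is known. We require $\delta_1\le\delta/2$, $\delta_n\le\delta_{n-1}/2$ and $L_n\delta_n\le2^{-n}$, where $L_n$ is the Lipschitz constant of $\Gamma_n^{-1}$ with respect to $|\cdot|_0$.

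For $n\ge2$ we impose one more condition, which protects the estimates of step $n-1$. Consider any flow $\tilde\Psi_t=\tilde\Gamma\circ R_t^{\tilde\Omega}\circ\tilde\Gamma^{-1}$, where $\tilde\Omega=\Omega_n$ on $\Lambda_n$ and $\tilde\Gamma$ is a $\mu$-preserving homeomorphism with $\sup|\tilde\Gamma-\Gamma_n|_0\le2\delta_n$. Under $\mu$, the processes $\tilde\Psi_tu$ and $\Psi^{(n)}_tu$ have the same laws as $\tilde\Gamma R^{\tilde\Omega}_tu$ and $\Gamma_nR_t^{\Omega_n}u$, respectively. The modes in $\Lambda_n$ of the latter two processes differ by at most $2\delta_n$. Each of their modes is bounded by a multiple of $1+|u|_{-s}$ for $|t|\le n$. So every polynomial $g$ in the modes of $\Lambda_n$ satisfies
\[
\E\sup_{|t|\le n}\big|g(\tilde\Gamma R^{\tilde\Omega}_tu)-g(\Gamma_nR_t^{\Omega_n}u)\big|\les_{g,n}\delta_n .
\]
By \eqref{eq:count}, estimate \ref{P4} of step $n-1$ holds for every measure preserving flow when $|k|$ is large. The remaining estimates in \ref{P2}--\ref{P4} involve finitely many polynomials. We take $\delta_n$ so small that their left-hand sides change by at most $\delta_{n-1}$ when $\Psi^{(n)}$ is replaced by any such $\tilde\Psi$.

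\emph{Step 2. The limit.} By \ref{P1},
\[
\sup|\Gamma_{n+1}-\Gamma_n|_0\le\delta_n,\qquad\sup|\Gamma_{n+1}^{-1}-\Gamma_n^{-1}|_0\le L_n\delta_n\le2^{-n}.
\]
Hence $\Gamma_n$ and $\Gamma_n^{-1}$ converge uniformly on $\bH^{-s}$. Their limits are continuous, preserve $\mu$, and are inverse to each other. We call them $\Gamma$ and $\Gamma^{-1}$. Clearly $\sup|\Gamma-\id|_0\le\delta$, and (c) follows from \ref{P5}.

The sets $\Lambda_n$ exhaust the lines, and we define $\Omega$ by $\Omega=\Omega_n$ on $\Lambda_n$. Put $\Psi^{(\infty)}:=\Phi$. By Step 1, the estimates \ref{P2}--\ref{P4} of step $n$ remain true if $\Psi'$ is replaced by $\Psi^{(N)}$ with $n<N\le\infty$, and $\delta_n$ by $2\delta_n$. We use them in this form below.

\emph{Step 3. Absolute convergence.} Fix $T\in\bN$. In this step, implied constants may depend on $T$ and on the construction, but not on $k$. Let $k\in\bZ^d_+$ and $n_0=\max(T,\lceil|k|\rceil)$. For the pairs in $\Lambda_T$ we use \eqref{eq:count}. For the steps $T\le n<n_0$ we use \ref{P4}, noting that $|k|>n$ for such $n$. This gives
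\begin{equation}\label{eq:early}
\sum_{P\subset\Lambda_{n_0},\ k(P)=k}[I_P]_{\Psi^{(N)},T}\les|k|^2,\qquad n_0\le N\le\infty .
\end{equation}
Let $e_l\in E_k$. Since $\sup|\Gamma_{n_0}-\id|_0\le1$,
\[
\E\sup_{|t|\le T}|x_l\circ\Psi^{(n_0)}_t|\le1+\E\sup_{|t|\le T}|\pi_ke^{tA}u|_0\le1+\E|\pi_ku|_0+2T\,\E|\pi_kAu|_0\les1 .
\]
Together with \eqref{eq:early} for $N=n_0$, this shows that $D_T(x_l;\Lambda_{n_0},\Psi^{(n_0)})\les|k|^2$. For $n>n_0$, property \ref{P2} gives $D_T(x_l;\Lambda_n,\Psi^{(n)})\le\delta_{n-1}$. We now add \eqref{eq:early} for $N=\infty$ and the estimates \ref{P4} of all steps $n\ge n_0$, and obtain
\[
\sum_{k(P)=k}[I_P]_{\Phi,T}\les|k|^{4d+6}.
\]
With $\beta=5d+7$, the sum \eqref{eq:abs} along the orbit of $u$ therefore has finite expectation. Almost surely, it is finite for all $T$.

\emph{Step 4. The equation and the chain rule.} Let $F$ be a monomial and $T\in\bN$. Choose $n_1\ge T$ with $F\in\clF_{n_1}$, and write $u(t)=\Phi_tu$. By \ref{P2}, we have $D_T(F;\Lambda_{n+1},\Phi)\le2\delta_n$ for $n\ge n_1$. These bounds are summable. So, almost surely and uniformly for $|t|\le T$,
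\begin{equation}\label{eq:identity}
F(u(t))-F(u(0))=\lim_{n\to\infty}\sum_{P\subset\Lambda_n}\int_0^tG_P^F(u(\tau))\,d\tau .
\end{equation}
For $F=x_l$, this identity and Step 3 give \eqref{eq:weak}. Next, let
\[
\Delta_n(m,t):=\sum_{P\subset\Lambda_{n+1},\ P\not\subset\Lambda_n}m_P\int_0^tG_P^F(u(\tau))\,d\tau .
\]
By \ref{P2} and \ref{P3}, the expectation of $\sup_{m\in\clM}\sup_{|t|\le T}|\Delta_n(m,t)|$ is at most $\delta_{n-1}+2\delta_n$ for $n>n_1$. Thus, almost surely,
\begin{equation}\label{eq:dom}
\sum_{n\ge1}\ \sup_{m\in\clM}\sup_{|t|\le T}|\Delta_n(m,t)|<\infty .
\end{equation}
Let $\chi$ be a mollifier and $m^\eps=\chi(\eps\,\cdot)$. For fixed $\eps$, the series over $P$ which represents the integral in \eqref{eq:chain} converges absolutely. That integral therefore equals
\[
\sum_{P\subset\Lambda_1}m^\eps_P\int_0^tG_P^F(u(\tau))\,d\tau+\sum_{n\ge1}\Delta_n(m^\eps,t).
\]
Each term is a finite sum, and $m^\eps\to1$ pointwise. Since $c_\chi m^\eps\in\clM$, the series is dominated by $c_\chi^{-2}$ times the series \eqref{eq:dom}. So this expression converges to the right-hand side of \eqref{eq:identity}, uniformly for $|t|\le T$. The exceptional set does not depend on $\chi$, and there are countably many $F$ and $T$. By linearity in $F$, this proves (a).

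\emph{Step 5. Conservation of energy.} For every $v\in\bH^{-s}$,
\[
|(\Gamma v)^\eps|_0^2-|v^\eps|_0^2=\sum_{n\ge1}\Big(|(h_n\Gamma_nv)^\eps|_0^2-|(\Gamma_nv)^\eps|_0^2\Big).
\]
By \ref{P1}, the $n$-th term is bounded by $c_\chi^{-2}\delta_n$. It tends to zero with $\eps$, because $h_n$ acts on finitely many modes and preserves their norm. So the left-hand side tends to zero boundedly, and hence in $L^2(\mu)$. We apply this to $v=\Gamma^{-1}u$ and to $R_t^\Omega v$, both of which have law $\mu$. Combined with \eqref{eq:linenergy}, it gives (b).
\end{proof}

The two main results follow from the properties of the linear flows.

\begin{Theorem}\label{thm:mixing}
Let $d\ge2$ and $s>d/2$. There are a continuous group $(\Phi_t)_{t\in\bR}$ of $\mu$-preserving homeomorphisms of $\bH^{-s}$ and an invariant set $\Sigma$ of full measure such that
\begin{enumerate}
\item for every $u\in\Sigma$, the orbit $t\mapsto\Phi_tu$ is a weak solution of \eqref{eq:euler} and satisfies the chain rule;
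\item for every $t$ and every mollifier, $|(\Phi_tu)^\eps|_0^2-|u^\eps|_0^2\to0$ in $L^2(\mu)$ as $\eps\to0$;
\item $\Phi$ is mixing with respect to $\mu$.
\end{enumerate}
In particular, $(\Phi_t)_*\nu\to\mu$ weakly as $t\to\infty$ for every probability measure $\nu\ll\mu$. Moreover, for $\mu$-almost every $u$,
\[
\lim_{T\to\infty}\frac1T\int_0^T\frac12|\pi_k\Phi_tu|_0^2\,dt=d-1\qquad\text{for all }k\in\bZ^d_+ .
\]
\end{Theorem}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:mixing}}]
We apply Theorem~\ref{thm:conj} with $\kappa=1$. Let $\Sigma$ be the set of all $u$ whose orbit is a weak solution and satisfies the chain rule. It is invariant, because Definition~\ref{def:weak} is invariant under translations in time. The map $\Gamma$ is an isomorphism between $R^\Omega$ and $\Phi$, so (c) follows from Lemma~\ref{lem:linear}. The last two assertions follow from mixing and from Birkhoff's ergodic theorem.
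\end{proof}

\begin{Theorem}\label{thm:integrable}
Let $d\ge2$ and $s>d/2$. There is a measure preserving flow with the properties {\rm(a)} and {\rm(b)} of Theorem~\ref{thm:mixing} which commutes with the translations of $\bT^d$, has only almost periodic orbits in $\bH^{-s}$, and is not ergodic. Moreover, for $\mu$-almost every $u$ there are infinitely many weak solutions with initial value $u$ which satisfy the chain rule.
\end{Theorem}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:integrable}}]
We apply Theorem~\ref{thm:conj} with $\kappa=0$. Then $R^\Omega_t=\Theta_{t\Omega}$ commutes with the translations, and so does $\Gamma$. Each orbit of $R^\Omega$ is a uniform limit in $\bH^{-s}$ of trigonometric polynomials in $t$, so it is almost periodic. The same is then true of its image under the continuous map $\Gamma$. The functions $u\mapsto|\pi_k\Gamma^{-1}u|_0^2$ are invariant under $\Phi$ and are not almost surely constant. Hence $\Phi$ is not ergodic.

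For $N\in\bN$, let $\Phi^N$ be the flow obtained with $\lambda_0=N$ and $\delta=1/N$, and let $k=(1,0,\dots,0)$. For almost every $u$ we have $\hat u_k\ne0$, and all the orbits $u^N(t)=\Phi_t^Nu$ are weak solutions which satisfy the chain rule. The bound on $\Gamma-\id$ gives
\[
\sup_{t\in\bR}\big|\hat u^N_k(t)-e^{\ii Nt}\hat u_k\big|\le\frac2N .
\]
For $N\ne N'$ we have $\sup_t|e^{\ii Nt}-e^{\ii N't}|=2$. So the solutions $u^N$ with $N>2/|\hat u_k|$ are pairwise distinct.
\end{proof}

\appendix
\section{Nambu fields and fast rotations}\label{app}

\begin{Lemma}\label{lem:nambu}
On a Euclidean space of dimension $N\ge3$, the following are Nambu fields in the sense of \eqref{eq:nambu}:
\begin{enumerate}
\item every skew-symmetric linear field;
\item every homogeneous quadratic field $V$ with $x\cdot V=0$ and $\Delta V=0$;
\item the push-forward of a Nambu field under a diffeomorphism $\gamma$ which preserves volume and norm, and for which $\gamma^{\pm1}-\id$ are bounded together with all their derivatives.
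\end{enumerate}
\end{Lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{lem:nambu}}]
Let $L(x)$ be an antisymmetric matrix whose entries are homogeneous polynomials of degree $q$, and assume that $\partial_bL^{ab}=0$. The tensor
\[
\clT^{abc}=L^{ab}x_c+L^{bc}x_a+L^{ca}x_b
\]
is totally antisymmetric and satisfies $\partial_b\clT^{abc}=(2-q-N)L^{ac}$. Hence $\clN\clT=(N+q-2)L(x)x$. For $q=0$ this is (a).

For (b), note that $0=\Delta(x\cdot V)=2\Div V$. So $L^{ab}=\frac13(\partial_bV^a-\partial_aV^b)$ satisfies $\partial_bL^{ab}=0$. We have $x_b\partial_bV^a=2V^a$ by homogeneity, and $x_b\partial_aV^b=-V^a$ because $x\cdot V=0$. Thus $L(x)x=V$.

For (c), let $e=|x|^2/2$. Integration by parts and the antisymmetry of $\clT$ give, for all $f,g\in C_c^\infty$,
\[
\int g\,(\clN\clT)\cdot\nabla f\,dx=\int\clT^{abc}\,\partial_af\,\partial_bg\,\partial_ce\,dx .
\]
This identity characterizes $\clN\clT$ and involves only the volume and the function $e$. Both are preserved by $\gamma$, so $\gamma_*\clN\clT=\clN\gamma_*\clT$. Here $\gamma_*\clT$ is the push-forward of $\clT$ as a contravariant tensor. It again has polynomial growth together with its derivatives.
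\end{proof}

The last lemma is the classical averaging principle. We use the notation of Section~\ref{sec:averages}.

\begin{Lemma}\label{lem:fast}
Let $\omega$ be supported on the new lines and rationally independent on them, and let $\Psi^\lambda_t=\Theta_{\lambda t\omega}\circ\Psi_t$. If $g\in L^2(\mu)$ is continuous on $\bH^{-s}$, then $[g]_{\Psi^\lambda,T}\to[\,\overline g\,]_{\Psi,T}$ as $\lambda\to\infty$.
\end{Lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{lem:fast}}]
Since $\overline g\circ\Psi^\lambda_t=\overline g\circ\Psi_t$, we may subtract $\overline g$ and assume that $\overline g=0$. Fix $u$. The function $(\tau,\theta)\mapsto g(\Theta_\theta\Psi_\tau u)$ is continuous on $[-T,T]\times\mathbb T$ and has mean zero in $\theta$. It is therefore a uniform limit of finite sums $\sum_{\nu\ne0}c_\nu(\tau)e^{\ii\nu\cdot\theta}$, with integer vectors $\nu$ and smooth $c_\nu$. As $\nu\cdot\omega\ne0$, integration by parts shows that
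\[
\int_0^tc_\nu(\tau)e^{\ii\lambda\tau\,\nu\cdot\omega}\,d\tau=O(1/\lambda)
\]
uniformly for $|t|\le T$. Hence $\sup_{|t|\le T}|\int_0^tg(\Psi^\lambda_\tau u)\,d\tau|\to0$ for every $u$. These suprema have norm at most $2T\|g\|_{L^2(\mu)}$ in $L^2(\mu)$, so they also tend to zero in $L^1(\mu)$.
\end{proof}

\end{document}
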